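\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{a4wide}
\usepackage{enumerate}
\usepackage{hyperref}

\def\Z{\mathbf{Z}}
\def\Q{\mathbf{Q}}
\def\F{\mathbf{F}}
\def\R{\mathbf{R}}
\def\OL{\mathcal{O}}
\def\GL{\mathrm{GL}}
\def\GSp{\mathrm{GSp}}
\def\End{\mathrm{End}}
\def\Hom{\mathrm{Hom}}
\def\Sym{\mathrm{Sym}}
\def\Sel{\mathrm{Sel}}
\def\ad{\mathrm{ad}}
\def\asp{\mathrm{asp}}
\def\spc{\mathrm{sp}}
\def\loc{\mathrm{loc}}
\def\eps{\epsilon}
\def\Vbar{\overline{V}}
\def\vt{\widetilde{v}}
\def\EE{\mathcal{E}}
\def\KK{\mathcal{K}}
\def\TT{\mathcal{T}}
\def\LL{\mathcal{L}}
\def\BB{\mathcal{B}}
\DeclareMathOperator{\Spec}{Spec}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title{Bloch--Kato conjectures for adjoint motives of hyperelliptic Jacobians}
\author{Claude}
\date{Autonomous unpublished manuscript}

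\maketitle
\tableofcontents

\section{Introduction}

Let $A$ be a principally polarized abelian variety of dimension $g$ over a number field $K$, and let
$\rho: G_K \rightarrow \GSp_{2g}(\Z_p)$ be its $p$-adic representation. Over $\Q_p$ there is a decomposition
$$\ad^0(\rho) = \asp^0(\rho) \oplus \wedge^2_0(\rho),$$
where $\asp^0(\rho)$ is the Lie algebra of the symplectic group. Both summands are pure of weight zero, so the
conjectures of Bloch and Kato~\cite{BK} predict that their Selmer groups $H^1_f$ vanish. This prediction makes no
reference to the Hodge numbers of $A$ or to the nature of $K$. One also expects that
$H^2(G_{K,S},\asp^0(\rho)) = 0$. This is a non-abelian analogue of Leopoldt's conjecture. It says that the
deformations of $\rho$ with fixed similitude character are unobstructed.

\medskip

The general results on adjoint Selmer groups all pass through automorphic forms. They begin with the work of
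Flach~\cite{Flach} and Wiles~\cite{W} on elliptic curves over $\Q$. For distinct Hodge--Tate weights and CM base
fields, there are now very general theorems of Allen~\cite{Allen}, Newton--Thorne~\cite{NT}, and
A'Campo--Hevesi--Thorne--Whitmore~\cite{AHTW}. Calegari, Geraghty and Harris~\cite{CGH} went beyond regular weights
by treating modular abelian surfaces over $\Q$ at a set of primes of density one. These methods do not reach generic
abelian varieties of dimension $g \ge 3$, whose Hodge--Tate weights have multiplicity $g$
(see~\cite[\S1.4.2]{BCGP}). Nor do they reach general base fields.

In this paper we prove both predictions at $p = 2$ for large families of generic abelian varieties, in every
dimension $g \ge 3$ and over every number field. No automorphic forms are used. From now on $p = 2$. We say that
$A/K$ \emph{satisfies} (BK) if all of the following hold.
\begin{enumerate}[(a)]
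\item The image of $\rho$ is open in $\GSp_{2g}(\Z_2)$. In particular, $\End(A_{\overline{K}}) = \Z$.
\item $H^1_f(K,\asp^0(\rho)) = 0$.
\item $H^2(G_{K,S},\asp^0(\rho)) = 0$ for every finite set $S$ containing the bad places and the places above $2\infty$.
\item If $g$ is odd, then $H^1_f(K,\ad^0(\rho)) = 0$.
\end{enumerate}
Put $n = 2g+1$. For distinct $e_1,\ldots,e_n,t \in K$, let $A_{e,t}$ be the Jacobian of the curve
$$y^2 = (x-t)(x-e_1) \cdots (x-e_n).$$
Our first result concerns the field of rational numbers.

\begin{theorem} \label{theorem:main}
Let $g \ge 60$, and let $e_1,\ldots,e_n$ be any distinct integers. Then the set of $t \in \Q$ such that
$A_{e,t}/\Q$ satisfies {\rm (BK)} has positive lower density, when rational numbers are ordered by height.
\end{theorem}

For other fields and smaller $g$, we prove the following.

\begin{theorem} \label{theorem:general}
Let $K$ be any number field, with $r_1$ real and $r_2$ complex places. Assume that
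$$\delta := r_1 \, \frac{g(g-1)}{2} + r_2 \, g^2 \ge 3,$$
which is automatic if $g \ge 3$. Let $\Sigma$ be a finite set of places of $K$. Then:
\begin{enumerate}
\item The set of $(e,t) \in K^{2g+2}$ such that $A_{e,t}$ satisfies {\rm (BK)} is dense in $\prod_{v \in \Sigma} K_v^{2g+2}$.
\item If $\sqrt{-1} \notin K$, then for every $e$ the set of $t \in K$ such that $A_{e,t}$ satisfies {\rm (BK)} is dense
in $\prod_{v \in \Sigma} K_v$.
\end{enumerate}
In particular, the curves over $K$ whose Jacobians satisfy {\rm (BK)} are Zariski dense in the moduli space of
hyperelliptic curves of genus $g$.
\end{theorem}

The integer $\delta$ is the defect usually denoted by $l_0$. By Poitou--Tate duality, (a) and (b) imply that
$H^1_f(K,\asp^0(\rho)(1))$ has dimension exactly $\delta$, and (c) then says that this group injects into the local
cohomology at $2$. A large defect is an obstacle to patching, but it helps us: the probability that our argument
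fails is about $2^{2-\delta}$. Theorem~\ref{theorem:general} includes elliptic curves over any field with at least
three complex places.

These theorems fall short of the full conjecture in several ways. They concern only $p = 2$ and Jacobians with
rational $2$-torsion, and they do not apply to every member of a family. The summand $\wedge^2_0(\rho)$ is treated only
for odd $g$, because part~(1) of Lemma~\ref{lemma:algebra} fails for it when $g$ is even. The bound $g \ge 60$ comes
from a crude sieve estimate and has not been optimized. Finally, we prove nothing about special values, since the
$L$-functions in question are not known to continue to $s = 1$.

\section{Relation with descent on elliptic curves}

A lattice in $\asp^0(\rho)$ has trivial Galois action modulo $2$. Its mod $2$ Selmer group is therefore the kernel of
a matrix of quadratic residue symbols, as in classical $2$-descent. Descent for Bloch--Kato Selmer groups of individual
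hyperelliptic Jacobians was developed by Dogra~\cite{Dogra} and refined by Berry~\cite{Berry}, for the weight $-2$
representation $\wedge^2 \rho$.

The usual way to shrink a Selmer group is to twist. That is useless here, because the adjoint representation does not
see twists. We must move in moduli instead, and we borrow two ideas from the theory of elliptic curves. The first is
to study Selmer groups in a pencil by prescribing all the bad primes except one for each singular fibre. It is due
to Swinnerton-Dyer and was developed by Colliot-Th\'el\`ene, Skorobogatov and Swinnerton-Dyer~\cite{CSS}. For split
singular fibres, the work of Green, Tao and Ziegler replaces Schinzel's hypothesis in such arguments
(see~\cite{HSW}), and Kai~\cite{Kai} has extended it to number fields. Koymans and Pagano~\cite{KP} combined Kai's
theorem with $2$-descent. The second idea is to average the order of a Selmer group while treating the residue symbols
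as random. It goes back to Heath-Brown~\cite{HB} and Swinnerton-Dyer~\cite{SD}.

The new point is that this average can be bounded for the adjoint representation. The local conditions at the $n$
singular fibres form a configuration of subspaces with very few subobjects and very few compatible bilinear forms
(Lemma~\ref{lemma:algebra}). The count is closed by the identity $nd = 2m$ in that lemma, which expresses the rigidity
of the pencil in the sense of Katz~\cite{Katz}. We never compute the Bloch--Kato condition at $2$. We use only its
dimension and its local constancy.

\section{Descent Theorems}

\subsection{Three lattices}

Let $V$ be the $2$-adic Tate module of $A = A_{e,t}$, let $\Gamma^2 V \subset V \otimes V$ be the module of symmetric
tensors, and let $\omega \in (\wedge^2 V)(-1)$ be the polarization. We use the lattices
$$T_1 = (\Gamma^2 V)(-1) = \mathfrak{sp}(V), \qquad T_2 = \Hom(T_1,\Z_2(1)) = \Sym^2 V, \qquad
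T_3 = (\wedge^2 V)(-1)/\Z_2 \omega,$$
the last one only when $g \ge 3$ is odd. They are unchanged by quadratic twists of $A$. We write $T$ for any one of
them, and put $W = T \otimes \Q_2$, $M = T/2T$ and $m = \dim M$.

The Weierstrass points identify $\Vbar = V/2V$ with the space of vectors of even weight in $\F_2^n$, and the Weil pairing
with the dot product. So $M$ is a trivial Galois module which does not depend on $(e,t)$. The difference of the
Weierstrass points above $t$ and $e_i$ is the vector $v_i$ whose only zero coordinate is the $i$th. We have
$\langle x,v_i \rangle = x_i$, and $\langle v_i,v_j \rangle = 1$ for $i \ne j$. Write
$x \wedge y = x \otimes y + y \otimes x$, and define subspaces $U_i$ and $R_i$ of $M$ as follows:
$$\begin{array}{c|c|c|c}
T & M & U_i & R_i \\ \hline
T_1 & \Gamma^2 \Vbar & \Gamma^2(v_i^{\perp}) & v_i \wedge \Vbar + \F_2 \, v_i \otimes v_i \\
T_2 & \Sym^2 \Vbar & \Sym^2(v_i^{\perp}) & v_i \cdot \Vbar \\
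T_3 & \wedge^2 \Vbar/\omega & \wedge^2 (v_i^{\perp}) & v_i \wedge v_i^{\perp}
\end{array}$$
The spaces $U_i$ and $R_i$ for $T_2$ are the annihilators of the spaces $R_i$ and $U_i$ for $T_1$. Put $d = \dim R_i$.
For $T_1$ let $Y_0 = \wedge^2 \Vbar \subset M$. For $T_2$ let $Y_0$ be its annihilator, the space of squares.

\begin{lemma} \label{lemma:algebra} The following hold for each of the three lattices.
\begin{enumerate}
\item $M = R_j \oplus U_i$ for $i \ne j$. Moreover $\sum R_i = M$, $\bigcap U_i = 0$, and $nd = 2m$.
\item Call a subspace $Y \subset M$ \emph{balanced} if $Y = (Y \cap R_j) \oplus (Y \cap U_i)$ for all $i \ne j$.
The only balanced subspaces are $0$, $M$, and (for $T_1$ and $T_2$) the space $Y_0$. We have
$\sum (Y_0 \cap R_i) = Y_0 = \bigcap (Y_0 + U_i)$.
\item There are at most two symmetric bilinear forms $B$ on $M$ with $B(R_i,U_i) = 0$ for all $i$.
\end{enumerate}
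\end{lemma}

\begin{proof}
View $\Gamma^2 \Vbar$ as the space of symmetric $n \times n$ matrices with zero row sums. Contraction with $v_i$ gives the
$i$th row. The subspace $\wedge^2 \Vbar$ consists of the matrices with zero diagonal, and $\omega$ has $i$th row $v_i$.
Parts~(1) and~(2) for $T_2$ follow from the case of $T_1$ by duality.

(1) The direct sum decomposition follows from $\Vbar = \F_2 v_j \oplus v_i^{\perp}$. We have $d = 2g$ for $T_1$ and
$d = 2g-2$ for $T_3$, which gives $nd = 2m$. For $T_1$, the tensors $v_i \otimes v_i$ and $v_i \wedge v_j$ span $M$, and
$U_i$ is the space of matrices with zero $i$th row. For $T_3$, all the $v_i \wedge v_j$ with $i \neq j$ are congruent
modulo $\sum v_i \wedge v_i^{\perp}$. This sum is therefore the kernel of the pairing $\wedge^2 \Vbar \rightarrow \F_2$,
and it does not contain $\omega$ because $g$ is odd. An element of $\bigcap U_i$ gives an endomorphism of $\Vbar$ with
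every $v_i$ as an eigenvector, so it is a multiple of $\omega$.

(2) Let $Y$ be balanced, and let $Y_i$ be its image in $M/U_i$. For distinct $i,j,j',k$, the space $Y_i$ is stable under
the composite of the isomorphisms
$$M/U_i \simeq R_j \simeq M/U_k \simeq R_{j'} \simeq M/U_i.$$
All the $Y_i$ and all the $Y \cap R_j$ have the same dimension. By (1), $Y = 0$ if this dimension is $0$, and $Y = M$ if it is $d$.

For $T_1$, the $i$th row identifies $M/U_i$ with $\Vbar$. The element of $R_j$ with $i$th row $x$ is
$v_j \wedge x + x_i v_j \otimes v_j$, and its $k$th row is $x + (x_i + x_k) v_j$. So the composite is
$$x \mapsto x + (x_i + x_k)(v_j + v_{j'}).$$
Suppose that $n \ge 5$ and $0 \ne x \in Y_i$. Choose $k$ with $x_k \ne x_i$. Then $Y_i$ contains every vector of weight two
supported away from $\{i,k\}$. Repeating this with one of these vectors gives $v_i^{\perp} \subset Y_i$. If
$Y \ne M$, it follows that $Y_i = v_i^{\perp}$ for all $i$. Hence $Y \subset \wedge^2 \Vbar$ and
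$Y \cap R_j = v_j \wedge \Vbar$, so $Y = Y_0$. Suppose that $n = 3$. A balanced plane would contain the three lines $U_i$,
which span $M$, and a balanced line equals $\bigcap R_j = Y_0$. The last assertion holds because $Y_0$ is spanned by
the $v_i \wedge v_j$, and $Y_0 + U_i$ is cut out by the $i$th diagonal entry.

For $T_3$, both $R_i$ and $M/U_i$ are identified with $v_i^{\perp}/v_i$, and $R_j \rightarrow M/U_i$ is induced by the
transposition $(i\,j)$. So the composite is a $3$-cycle on $\{j,j',k\}$. If $x \in v_i^{\perp}$ is neither $0$ nor $v_i$,
then $x + \sigma x$ has weight two for a suitable such cycle $\sigma$. The $3$-cycles generate a group which is transitive
on the vectors of weight two in $v_i^{\perp}$. So $Y_i$ is zero or everything.

(3) For $T_1$, let $N_{ab}$ be the matrix whose only non-zero off-diagonal entries are at $(a,b)$ and $(b,a)$. These form a
basis, and $U_i$ is spanned by the $N_{bc}$ with $b,c \ne i$. We have
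$$v_i \otimes v_i = \sum_{i \notin \{b,c\}} N_{bc}, \qquad v_a \wedge v_i = v_a \otimes v_a + v_i \otimes v_i + N_{ai}.$$
So $B(N_{ai},N_{bc}) = B(v_a \otimes v_a,N_{bc})$ whenever $i \notin \{b,c\}$. This vanishes for disjoint pairs. It also
shows that $\nu_b = B(N_{bi},N_{bc})$ is independent of $i$, and by symmetry of $c$. Expanding $v_b \otimes v_b$ gives
$\nu_b = (n-2) \nu_c = \nu_c$. Expanding $B(v_i \otimes v_i,N_{bc}) = 0$ gives $B(N_{bc},N_{bc}) = 0$. So $B$ is determined by $\nu_1$.

For $T_2$, view $B$ as a map to $\Gamma^2 \Vbar$. It sends the dual basis vector $N_{ab}^*$ into
$R_a \cap R_b = \F_2 \, v_a \wedge v_b$, say to $\nu_{ab} \, v_a \wedge v_b$. Symmetry gives $\nu_{ab} = \nu_{ac}$.

For $T_3$, the Weil pairing induces a perfect symmetric form $B_0$ on $M$ with $R_i^{\perp} = U_i$, because $g$ is odd.
So $B = B_0(\cdot,\varphi \, \cdot)$ for an endomorphism $\varphi$ preserving each $U_i$. The intersection of the $U_i$
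with $i \notin \{a,b,c\}$ is the line spanned by $N_{ab} + N_{bc} + N_{ca}$. These elements span $M$, and the four of them
supported on a set of four indices satisfy exactly one relation, namely that their sum is zero. So $\varphi$ is a scalar.
\end{proof}

\subsection{Local conditions}

For a place $v$, let $\LL_v = H^1_f(K_v,W)$ if $T = T_1$ or $T_3$, and let $\LL_v = 0$ if $T = T_2$. The Weil--Deligne
representations of abelian varieties are pure at all finite places. So for $T_1$ and $T_3$ and finite $v$ we have
$H^2(K_v,W) = 0$ and $H^1_f(K_v,W) = H^1_g(K_v,W)$, and the latter is all of $H^1(K_v,W)$ if $v \nmid 2$. For $T_2$ and
finite $v$ we have $H^0(K_v,W) = 0$, so that $\LL_v = H^1_f(K_v,W)$ if $v \nmid 2$.

Let $L_v \subset H^1(K_v,M) = K_v^{\times}/2 \otimes M$ be the image of the group of classes in $H^1(K_v,T)$ which map into
$\LL_v$. That group is saturated, and its $2$-torsion has dimension $m - h^0(K_v,W)$. Hence
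$$\dim L_v = m + \dim \LL_v - h^0(K_v,W).$$
This equals $m$ if $v \nmid 2\infty$. At odd places of good reduction, $L_v$ is the group of unramified classes. Put
$\chi(T) = \sum_v (\dim L_v - m)$. The Hodge numbers of $A$ give
\begin{equation} \label{eq:chi}
\begin{gathered}
\chi(T_1) = -\delta, \qquad \chi(T_2) = -r_1 g(g+1) - r_2 g(2g+1), \\
\chi(T_3) = -r_1 (g^2+g-2)/2 - r_2 (g^2-1).
\end{gathered}
\end{equation}
Let $\Sel(T) \subset K^{\times}/2 \otimes M$ be the Selmer group defined by the $L_v$. The spaces $L_v$ make sense for any
principally polarized abelian variety over $K_v$ with a trivialization of its $2$-torsion.

\begin{lemma} \label{lemma:constant}
In a family of such abelian varieties over a $K_v$-variety $X$, the space $L_v$ is a locally constant function on $X(K_v)$.
\end{lemma}

\begin{proof}
This is clear for archimedean $v$. For finite $v$, the Galois module $T/2^j T$ is locally constant for each $j$, by Krasner's lemma.
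For $T_2$, the space $L_v$ is the image of the finite group $H^0(K_v,W/T)$. If $2^j$ kills this group, then $L_v$ is
determined by $T/2^{j+1} T$.

For the other lattices, let $x_k \rightarrow x$ in $X(K_v)$, and let $\overline{c}$ lie in $L_v(x_k)$ for all $k$.
The dimension of $L_v$ is constant, so it is enough to show that $\overline{c} \in L_v(x)$. The class $\overline{c}$ lifts
to $H^1(K_v,T_x/2^j T_x)$ for all $j$, and hence to $H^1(K_v,T_x)$. This suffices if $v \nmid 2$. If $v | 2$, the
fibres near $x$ become semistable over a fixed extension $K'/K_v$, namely the field of $3$-torsion. So for each $j$, some
lift of $\overline{c}$ modulo $2^j$ defines an extension which, over $K'$, is the reduction of a lattice in a semistable
representation with Hodge--Tate weights in $[-1,1]$. These lifts form an inverse system of non-empty finite sets. Let $c$
be an element of the limit. Liu~\cite{Liu} proved that a $p$-adic representation of $G_{K'}$ is semistable if each of its
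reductions modulo $p^j$ is a quotient of two lattices in a semistable representation with weights in a fixed interval.
So $c$ maps into $H^1_g(K_v,W) = \LL_v$.
\end{proof}

For $T_1$ and $T_2$, put
$$\chi_v(Y_0) = \dim \left( L_v \cap H^1(K_v,Y_0) \right) - \dim Y_0.$$
At odd finite places the spaces $L_v$ for $T_1$ and $T_2$ are exact annihilators under local duality, and it follows that
$\chi_v(Y_0)$ is the same for the two lattices. The next lemma is needed only when $\sqrt{-1} \in K$.

\begin{lemma} \label{lemma:deep}
Let $v$ be an odd finite place of norm $q > n$.
\begin{enumerate}
\item If $A$ has semistable reduction of toric rank one at $v$, then $\chi_v(Y_0) \le 0$.
\item There is a non-empty open set of $(e,t) \in K_v^{2g+2}$ on which $\chi_v(Y_0) \le -1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $T = T_1$, and identify $M/Y_0$ with $\Vbar$ by $x \otimes x \mapsto x$. Then $\chi_v(Y_0)$ is $2g$ minus the
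dimension of the image of $L_v$ in $H^1(K_v,\Vbar)$.

(1) Let $\vt \in V$ generate the toric part. The inertia invariants of $T$ are $\Gamma^2(\vt^{\perp})(-1)$, which
contributes $2g-1$ dimensions of unramified classes. The submodule $\Z_2(1) \subset T$ spanned by $\vt \otimes \vt$
contributes a ramified class.

(2) Let $2^k$ exactly divide $q-1$, and let $E/K_v$ be a Tate curve whose parameter is a $2^k$th power. Then $G_{K_v}$ acts
trivially on $E[2^k]$. Complete $\vt$ to a basis $\vt,\vt'$ of its Tate module. The element $2^{-k} \vt' \otimes \vt'$ of $W/T$ is
invariant. Its coboundary maps to the non-zero character $(\eps^{-1}-1)/2^k$ with values in $\Vbar/\vt$, where $\eps$ is the
cyclotomic character. With the two classes from (1), this shows that the image of $L_v$ has dimension at least $3$ for $E$.

The curve $E$ is a twist of a Legendre curve, with parameter $\mu$ say. Let $h$ be monic of degree $2g-1$, with roots in $\OL_v$
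which are distinct and non-zero modulo $v$. As $s \rightarrow 0$, the curves
$$y^2 = x(x-s^2)(x - s^2 \mu) h(x)$$
degenerate to a stable curve of compact type. Their Jacobians extend to an abelian scheme whose fibre at $s = 0$ is the product of a
twist of $E$ and the Jacobian of $y^2 = x h(x)$. The second factor has good reduction and contributes $2g-2$ dimensions. So the
image has dimension at least $2g+1$ at $s = 0$. Now apply Lemma~\ref{lemma:constant}.
\end{proof}

\subsection{The linear system} \label{section:system}

Fix $e$. Let $S$ be a finite set of places, containing those above $2\infty$, such that $\OL_S$ is a principal ideal domain,
$e_i \in \OL_S$, and $e_i - e_j \in \OL_S^{\times}$ for $i \ne j$. Put
$$\EE = \OL_S^{\times}/2, \qquad \KK = \bigoplus_{v \in S} K_v^{\times}/2.$$
All symbols are written additively, with values in $\F_2$. The sum of the Hilbert symbols is a perfect pairing
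$\langle \, , \rangle$ on $\KK$. The space $\KK$ has dimension $2|S|$, and $\EE$ embeds in it as its own orthogonal complement.
For $w \notin S$, let $\psi_w$ be the quadratic residue symbol on the units at $w$.

Write $t = a/b$ and $l_i = a - e_i b$. The Jacobian of $y^2 = (bx-a)\prod (x-e_i)$, which is a twist of $A_{e,t}$, is an abelian scheme
over $X = \Spec \OL_S[a,b,(l_1 \cdots l_n)^{-1}]$. By Kummer theory, each class in $H^1(X,M)$ can be written uniquely as
$$\xi = x_0 + \sum_j l_j \otimes s_j, \qquad x_0 \in \EE \otimes M, \quad s_j = s_j(\xi) \in M.$$
Let $\Xi$ be the space of classes with $s_j \in R_j$ for all $j$. Put
$$s(\xi) = \sum_j s_j, \qquad \spc_i(\xi) = x_0 + \sum_{j \ne i} (e_i - e_j) \otimes s_j \in \EE \otimes M.$$
Let $\TT$ be the image of $H^0(X,W/T) \rightarrow H^1(X,T) \rightarrow H^1(X,M)$. These classes come from torsion classes, so all their
specializations lie in $L_v$, at every place $v$.

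For $w \notin S$, say that $(a,b) \in \OL_w^2$ has \emph{type $i$} if $b$ is a unit and $l_i$ is a uniformizer. Then
$l_j \equiv (e_i - e_j) b \bmod w$. Given a uniformizer $\pi$, put $\gamma = \psi_w(b)$ and $\eta = \psi_w(l_i/b\pi)$.
The specialization of $\xi$ at such a point is the sum of $\pi \otimes s_i$ and the unramified class with value
\begin{equation} \label{eq:special}
\psi_w(\spc_i(\xi)) + \gamma \, s(\xi) + \eta \, s_i.
\end{equation}

\begin{lemma} \label{lemma:torsion} The following hold.
\begin{enumerate}
\item $\TT$ is an $m$-dimensional subspace of $\Xi$, and each map $s_i: \TT \rightarrow R_i$ is surjective.
\item At a point of type $i$, the space $L_w$ is spanned by $\TT$ and the unramified classes with values in $U_i$.
It contains no other unramified classes.
\item There is a linear map $\Theta_i: R_i \rightarrow \EE \otimes M/U_i$ with $\Theta_i(s_i(\theta)) = \spc_i(\theta)$
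for all $\theta \in \TT$.
\item The map $\theta \mapsto (s_i(\theta))_i$ identifies $\TT$ with the kernel of the sum $\bigoplus R_i \rightarrow M$.
\item For $T_1$ and $T_2$, if $\sqrt{-1} \notin K$, then $\Theta_i(R_i \cap Y_0)$ is non-zero in $\EE \otimes M/(Y_0 + U_i)$.
\end{enumerate}
\end{lemma}

\begin{proof}
At a point of type $i$, the curve has a single node, of thickness two. By the Picard--Lefschetz formula, a generator $\tau$ of tame
inertia acts on $V$ by $x \mapsto x + 2u \langle \vt,x \rangle \vt$, where $u$ is a unit and $\vt$ lifts $v_i$. Choose $\vt'$ with
$\langle \vt,\vt' \rangle = 1$, and split off the plane spanned by $\vt$ and $\vt'$. One sees that $T^{\tau}$ reduces to $U_i$,
and that $T \cap (\tau-1)W$ reduces to $R_i$. So the classes in $L_w$ send $\tau$ into $R_i$, and $L_w$ contains the unramified classes
with values in $U_i$. In particular $\TT \subset \Xi$. Since $\bigcap U_i = 0$, the group $H^0(X,W/T)$ is finite. It is the torsion
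subgroup of $H^1(X,T)$, and its $2$-torsion is $M$. Hence $\dim \TT = m$.

The elements of $\frac{1}{2} T/T$ give classes whose values at $\tau$ fill out $v_i \wedge \Vbar$ for $T_1$, the space
$v_i \cdot v_i^{\perp}$ for $T_2$, and all of $R_i$ for $T_3$. We need one more class in each of the first two cases.
For $T_1$, take a symplectic basis containing $\vt$ and $\vt'$, and let $D \in \mathfrak{sp}(V)$ act by $1$ on one half of it and by $-1$ on
the other. Both $D$ and the monodromy are trivial modulo $2$, so $D/4$ is invariant in $W/T$. Its class sends $\tau$ to
$v_i \otimes v_i$. For $T_2$, the element $\vt'^2/4$ is invariant, and its class sends $\tau$ to the reduction of $\vt \vt' + \vt^2$.
This proves (1). Part (2) follows, because $\dim L_w = m = \dim R_i + \dim U_i$.

Scaling $(a,b)$ changes the Jacobian by a twist, so $T$ is geometrically constant on a punctured line through the origin. Restricting
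$\theta \in \TT$ to such a line shows that $s(\theta) = 0$. If $s_i(\theta) = 0$, then (2) and~\eqref{eq:special} give
$\psi_w(\spc_i(\theta)) \in U_i$ for all $w \notin S$, and so $\spc_i(\theta) \in \EE \otimes U_i$. This proves (3). If all the $s_i(\theta)$
vanish, then $\theta \in \EE \otimes \bigcap U_i = 0$. The kernel in (4) has dimension $nd - m = m$, so (4) follows.

For (5), let $\theta$ be the class of $x/2$, where $x = \vt' \otimes \vt'$ for $T_1$ and $x = \vt \vt'$ for $T_2$. It depends only on the image
$\overline{x} \in M$, which we may choose independently of $w$. We have $s_i(\theta) \in Y_0$ and $\overline{x} \notin Y_0 + U_i$. The group
$G_{K_w}$ acts on $V/\vt^{\perp}$ by a sign, and on $\vt$ by $\eps$ times that sign. So modulo $Y_0 + U_i$, the specialization of $\theta$ is the
character $(\eps^{\pm 1}-1)/2$ times $\overline{x}$. As this holds for all $w \notin S$, we get
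$\Theta_i(s_i(\theta)) \equiv (-1) \otimes \overline{x}$.
\end{proof}

For $\xi \in \Xi$, put $\Phi_i(\xi) = \spc_i(\xi) + \Theta_i(s_i(\xi)) \in \EE \otimes M/U_i$. By parts (3) and (4), and because $\bigcap U_i = 0$,
\begin{equation} \label{eq:torsion}
\TT = \{ \xi \in \Xi : s(\xi) = 0 \text{ and } \Phi_i(\xi) = 0 \text{ for all } i \}.
\end{equation}

Suppose now that $(a,b) \in \OL_S^2$ has type $i$ at every prime $w \notin S$ dividing $l_i$, for each $i$. Write the set of these primes as
$Q_i \sqcup \{u_i\}$, and put $Q = \bigsqcup Q_i$. Choose a generator $\pi_w \in \OL_S$ of each $w \in Q$. We attach two kinds of data to $(a,b)$.
\begin{enumerate}[(i)]
\item The \emph{data at $S$} are the space $L_S = \bigoplus_{v \in S} L_v$ and the images of the $l_i$ in $\KK$.
\item The \emph{data at $Q$} are the image $\lambda_w \in \KK$ of $\pi_w$, the symbols $\gamma_w$ and $\eta_w$ defined above, and the symbols
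$c_{ww'} = \psi_w(\pi_{w'})$ for $w \ne w'$. They satisfy the reciprocity law
$c_{ww'} + c_{w'w} = \langle \lambda_w,\lambda_{w'} \rangle$.
\end{enumerate}
The primes $u_i$ do not appear in these data. Given $\beta \in \F_2$, put $\beta_1 = \beta$ and
$$\beta_i = \beta + \langle l_1,l_i \rangle + \langle e_1 - e_i,l_1 \rangle + \langle e_i - e_1,l_i \rangle \qquad (i > 1).$$
For $w \in Q_j$, put $h_{iw} = \langle e_j - e_i,\lambda_w \rangle$ if $j \ne i$, and $h_{iw} = \langle -1,\lambda_w \rangle$ if $j = i$.
Consider the following linear system in the unknowns $\xi \in \Xi$ and $r_w \in R_i$ (for $w \in Q_i$):
\begin{gather}
\langle \Phi_i(\xi) + \Theta_i(r_w),\lambda_w \rangle + \gamma_w s(\xi) + \eta_w r_w + \sum_{w' \ne w} c_{ww'} r_{w'} = 0
\qquad (w \in Q_i), \label{eq:one} \\
\langle \Phi_i(\xi),l_i \rangle + \beta_i s(\xi) + \sum_{w \in Q_i} \langle \Theta_i(r_w),\lambda_w \rangle
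+ \sum_{w \in Q} \left( \gamma_w + h_{iw} + \langle \lambda_w,l_i \rangle \right) r_w = 0, \label{eq:two} \\
\loc_S(\xi) + \sum_{w \in Q} \lambda_w \otimes r_w \in L_S. \label{eq:three}
\end{gather}
The first two equations are imposed in $M/U_i$, for each $i$.

\begin{lemma} \label{lemma:system}
For one of the two values of $\beta$, the group $\Sel(T)$ is isomorphic to the space of solutions of this system.
\end{lemma}

\begin{proof}
A class unramified outside $S \cup Q \cup \{u_1,\ldots,u_n\}$ is uniquely of the form $\xi + \sum \pi_w \otimes r_w$. By
Lemma~\ref{lemma:torsion}, a Selmer class has $s_i \in R_i$ and $r_w \in R_i$ for $w \in Q_i$. To test the condition at $w \in Q_i$, subtract
$\theta \in \TT$ with $s_i(\theta) = s_i + r_w$. The difference is unramified, and its value must lie in $U_i$. By~\eqref{eq:special} and the
reciprocity law $\psi_w(c) = \langle c,\lambda_w \rangle$ for $c \in \EE$, this is~\eqref{eq:one}. In the same way, the condition at $u = u_i$ is
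$$\psi_u(\Phi_i(\xi)) + \psi_u(b) s(\xi) + \sum_{w \in Q} \psi_u(\pi_w) r_w = 0.$$
Add to it the equations~\eqref{eq:one} for all $w \in Q_i$. Let $\sum'$ denote a sum over $Q_i \cup \{u_i\}$. Hilbert reciprocity gives
$$\sum\nolimits' \psi_{w'}(c) = \langle c,l_i \rangle \quad (c \in \EE), \qquad
\sum\nolimits'_{w' \ne w} \psi_{w'}(\pi_w) = \langle \lambda_w,l_i \rangle + (\pi_w,l_i)_w.$$
The last symbol is $\gamma_w + h_{iw}$ if $w \notin Q_i$, and $\gamma_w + h_{iw} + \eta_w$ if $w \in Q_i$. So we obtain~\eqref{eq:two} with
$\beta_i = \sum' \psi_{w'}(b)$. Hilbert reciprocity for $(l_1,l_i)$ gives the stated relation between $\beta_i$ and $\beta_1$.
Finally, \eqref{eq:three} is the condition at $S$.
\end{proof}

\subsection{The first moment}

Fix points of $X(K_v)$ for $v \in S$, and hence data at $S$. The system makes sense for abstract finite sets $Q_i$ and any data
$(\lambda_w,\gamma_w,\eta_w,c_{ww'})$ which satisfy the reciprocity law. We give the set of such data the uniform measure. The system always has the
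$2^m$ solutions with $\xi \in \TT$ and $r = 0$. Call the data \emph{bad} for $T$ if there is a further solution for at least one value of $\beta$.

\begin{theorem} \label{theorem:moment}
Let the $|Q_i|$ tend to infinity in such a way that $|Q_i|/|Q_j| \rightarrow 1$. Then the probability that the data are bad for $T$ is at most
$$2^{2 + \chi(T)} + \Delta + o(1).$$
Here $\Delta = 0$ if $T = T_3$ or $\sqrt{-1} \notin K$. Otherwise
$\Delta = 2^{m^2 + m + 1} \prod_{v \in S} 2^{\chi_v(Y_0)}$.
\end{theorem}

\begin{proof}
Fix $\beta$. If there is a further solution, then there are at least $2^{m+1}$ solutions. So it suffices to show that the expected number of
solutions is at most $2^m (1 + 2^{1+\chi(T)} + \Delta/2) + o(1)$. We sort the pairs $(\xi,r)$ according to the span $Y \subset M$ of the $r_w$.

Write $\mu_w = (\lambda_w,\gamma_w,\eta_w)$ and $d_i(Y) = \dim (Y+U_i)/U_i$. Fix $\xi$, $r$ and the $\mu_w$. The sums $\sum_{w'} c_{ww'} r_{w'}$ define an
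affine map from the space of possible $(c_{ww'})$ to $\bigoplus_i ((Y+U_i)/U_i)^{Q_i}$. The cokernel of its linear part is dual to the space $C(r)$ of
tuples of linear forms $y_w$ on $Y$ such that
$$y_w(Y \cap U_i) = 0 \quad (w \in Q_i), \qquad y_w(r_{w'}) = y_{w'}(r_w) \quad (w \ne w').$$
So the equations~\eqref{eq:one} hold with probability at most $|C(r)| \prod_i 2^{-|Q_i| d_i(Y)}$. A tuple in $C(r)$ is determined by the $y_w$ for
a set of $w$ whose $r_w$ form a basis of $Y$. Thus $|C(r)| \le 2^{m^2}$, and $Y$ contributes at most
$$2^{m^2} \, |\Xi| \prod_i 2^{|Q_i| (\dim (Y \cap R_i) - d_i(Y))}.$$
For $i \ne j$ we have $\dim (Y \cap R_j) \le d_i(Y)$, because $R_j \cap U_i = 0$. If $Y$ is not balanced, one of these inequalities is strict. Summing them
gives $\sum_i (\dim (Y \cap R_i) - d_i(Y)) < 0$, and the contribution tends to zero.

If $Y$ is balanced, all the exponents vanish. Let the $\mu_w$ and the $r_w \in Y \cap R_i$ be independent and uniformly distributed. Then the
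contribution of $Y$ is at most
\begin{equation} \label{eq:bound}
\sum_{\xi \in \Xi} \mathbf{E} \left[ \, |C(r)| \cdot \mathbf{1}_{\xi} \right],
\end{equation}
where $\mathbf{1}_{\xi}$ indicates that the $r_w$ span $Y$, that~\eqref{eq:two} and~\eqref{eq:three} hold, and that
\begin{equation} \label{eq:modY}
\langle \Phi_i(\xi) + \Theta_i(r_w),\lambda_w \rangle + \gamma_w s(\xi) \equiv 0 \mod Y + U_i \qquad (w \in Q_i).
\end{equation}
The probability of~\eqref{eq:modY} tends to zero unless its left side vanishes identically in $\mu_w$ and $r_w$, for every $i$.
By Lemma~\ref{lemma:algebra}, there are three cases.

Suppose that $Y = 0$. Then only those $\xi$ with $\Phi_i(\xi) = 0$ and $s(\xi) \in U_i$ for all $i$ contribute in the limit. By~\eqref{eq:torsion},
there are $2^m$ of them.

Suppose that $Y = Y_0$. If $\sqrt{-1} \notin K$, then the left side of~\eqref{eq:modY} does not vanish identically for any $\xi$, by
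Lemma~\ref{lemma:torsion}(5). In general, identical vanishing forces $\Phi_i(\xi) \equiv 0 \bmod Y_0 + U_i$ for all $i$. Once the $s_j$ are given, this determines
$x_0$ modulo $\EE \otimes Y_0$, since $\bigcap (Y_0 + U_i) = Y_0$. So at most $2^{2m + |S| \dim Y_0}$ classes $\xi$ remain. The sum
$\sum \lambda_w \otimes r_w$ equidistributes in $\KK \otimes Y_0$, since $\sum (Y_0 \cap R_i) = Y_0$. So the limiting probability
of~\eqref{eq:three} is at most $|L_S \cap (\KK \otimes Y_0)| \, 2^{-2|S| \dim Y_0}$. The contribution is therefore at most $2^{m-1} \Delta + o(1)$.

Suppose that $Y = M$. With probability tending to one, every element of every $R_i$ occurs at least $m+2$ times among the $r_w$ with $w \in Q_i$.
In that case, let $(y_w) \in C(r)$, choose a basis $r_{w_1},\ldots,r_{w_m}$ of $M$, and define a bilinear form by $B(r_{w_k},\cdot) = y_{w_k}$.
For any $w$, the linear form $y_w - B(r_w,\cdot)$ kills $r_{w'}$ for all $w' \notin \{w,w_1,\ldots,w_m\}$, and so it is zero. Thus $B$ determines
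$(y_w)$, it is symmetric, and $B(R_i,U_i) = 0$. By Lemma~\ref{lemma:algebra}, $|C(r)| \le 2$.

Equations~\eqref{eq:two} and~\eqref{eq:three} together have the form
$$F(\xi) + \sum_j \sum_{w \in Q_j} G_j(\mu_w \otimes r_w) = 0 \quad \text{in} \quad Z = (\KK \otimes M)/L_S \oplus \bigoplus_i M/U_i,$$
for fixed linear maps $F$ and $G_j$. The double sum equidistributes in the span $Z'$ of the images of the $G_j$. So~\eqref{eq:bound} is at most
$2 |\Xi|/|Z'| + o(1)$. We have
$$\dim \Xi - \dim Z = (|S| m + nd) - (2|S|m - \dim L_S + nd) = \chi(T).$$
It remains to show that $Z'$ has codimension at most $m$. Let $(z,y_1,\ldots,y_n)$ be a linear form on $Z$ which kills $Z'$. Evaluating it on
$G_j((0,1,0) \otimes r)$ shows that $\sum y_i$ kills each $R_j$, so $\sum y_i = 0$. Evaluating it on $G_j((\lambda,0,0) \otimes r)$ expresses
$z(\lambda \otimes r)$ in terms of the $y_i$, so these determine $z$. Since $\bigcap U_i = 0$, the tuples $(y_i)$ with sum zero form a space of
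dimension $nd - m = m$.
\end{proof}

\section{Proofs}

We say that data at $Q$ are \emph{good} if they are not bad for any of the lattices under consideration.

\begin{lemma} \label{lemma:good}
Let $(a,b)$ be as in \S\ref{section:system}. If its data at $Q$ are good, then $A_{e,a/b}$ satisfies {\rm (BK)}.
\end{lemma}

\begin{proof}
Inertia at $u_i$ shows that the Lie algebra of the image of $\rho$ contains $\vt_i \otimes \vt_i$ for some lift $\vt_i$ of $v_i$. The $\vt_i$ span $V$,
and $\langle \vt_i,\vt_j \rangle \ne 0$ for $i \ne j$. So these elements and their brackets span $\mathfrak{sp}_{2g}(\Q_2)$. The similitude character
has open image, and (a) follows.

Let $H$ be the group of classes in $H^1(K,T)$ which map into $\LL_v$ for all $v$. It is saturated, so $H/2H$ injects into $\Sel(T)$. Since
$H^0(K,W) = 0$, we have $H[2] \simeq M$. By Lemma~\ref{lemma:system},
$$m + \operatorname{rank} H \le \dim \Sel(T) = m.$$
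So $H$ is finite. For $T_1$ and $T_3$, this gives (b) and (d). For $T_2$, it shows that $\asp^0(\rho)(1)$ has no non-zero class which is locally
trivial everywhere. Its unramified local cohomology vanishes away from $2$, and $H^2(K_v,\asp^0(\rho)) = 0$ for all $v$. So (c) follows from
Poitou--Tate duality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:general}]
By~\eqref{eq:chi}, the hypothesis $\delta \ge 3$ gives $\chi(T_1) \le -3$, $\chi(T_2) \le -9$ and $\chi(T_3) \le -5$. So
$\sum_T 2^{2+\chi(T)} < 2/3$.

We first choose $e$, the set $S \supset \Sigma$, and points $(a_v,b_v) = (t_v,1)$ for $v \in S$, in such a way that $\Delta < 1/10$ for each lattice.
If $\sqrt{-1} \notin K$, any choice will do, and we take $t_v$ in the given open sets for $v \in \Sigma$.

If $\sqrt{-1} \in K$, let $S_0$ contain $\Sigma$, the places above $2\infty$, the primes of norm at most $n$, generators of the class group, and a finite
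place $v_0 \notin \Sigma$. Let $S_1$ consist of $S_0$ and $k$ further primes. Using strong approximation away from $v_0$, choose $e_1,\ldots,e_n \in \OL_{S_1}$ one
at a time. We require that, for suitable $t_v$, the point $(e,t_v)$ lies in the given open sets at $\Sigma$, and in the open sets of
Lemma~\ref{lemma:deep}(2) at the $k$ further primes. We also require that each $e_i$ differs from all the earlier ones modulo every prime outside $S_1$ at which
two earlier ones are congruent. Then each prime outside $S_1$ divides at most one of the differences $e_i - e_j$ with $i < j$. Let $S$ be the union of $S_1$ and the primes
which divide one. At those primes take $t_v \in \OL_v$ distinct from all the $e_i$ modulo $v$, so that the curve has a single node. At the remaining places of $S$,
take any $t_v$ distinct from the $e_i$. By Lemma~\ref{lemma:deep},
$$\sum_{v \in S} \chi_v(Y_0) \le \sum_{v \in S_0} \dim H^1(K_v,M) - k.$$
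So $\Delta < 1/10$ if $k$ is large.

By Theorem~\ref{theorem:moment}, there exist good abstract data. We realize them by choosing the prime elements $\pi_w \in \OL_S$ one at a time. Dirichlet's
theorem allows us to prescribe $\lambda_w$ and the symbols $\psi_{w'}(\pi_w)$ for the earlier $w'$, and the other symbols then follow by reciprocity. For
$w \in Q_i$, choose a local point of type $i$ with the prescribed $\gamma_w$ and $\eta_w$.

Put $S' = S \cup Q$. We now use the following theorem of Kai~\cite[\S13]{Kai}, which for $K = \Q$ is~\cite[Proposition~1.2]{HSW}. Given non-empty open subsets
of $K_v^2$ for the finite $v \in S'$, and a non-empty open cone in $(K \otimes \R)^2$, there is a pair $(a,b) \in \OL_{S'}^2$ in all of them such that the
$a - e_i b$ generate distinct prime ideals $u_i$ of $\OL_{S'}$. Take small neighbourhoods of the chosen local points, and a narrow cone through the archimedean one.
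By Lemma~\ref{lemma:constant}, the pair $(a,b)$ has the prescribed data at $S$ and at $Q$. Lemma~\ref{lemma:good} completes the proof.
\end{proof}

For Theorem~\ref{theorem:main}, we must show that the symbols attached to the small prime factors of a random pair of integers are close to uniformly
distributed. Let $K = \Q$, and fix $e$. Implied constants may depend on $e$. Let $S_0$ consist of $\infty$ and the primes dividing $2\prod_{i<j} (e_i - e_j)$.
Let $j_0 < J$ be large integers, and put $p_0 = \exp(j_0)$ and $z = \exp(J)$. Give $\Omega = \prod_{p \le z} \Z_p^2$ its Haar measure.

Let $\Omega^0 \subset \Omega$ be defined by the following conditions. The components at $p \le p_0$ lie in a fixed compact open set, of measure at least
$1 - 1/p_0$, on which no $l_i$ vanishes at any $p$. For $p > p_0$, the pair $(a,b)$ is non-zero modulo $p$, and $p^2 \nmid l_i$ for all $i$.
Then $\Omega^0$ has measure $1 - O(1/p_0)$. To a point of $\Omega^0$ we attach the sets
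$$S = S_0 \cup \{ p \le p_0 : p \mid l_1 \cdots l_n \}, \qquad Q_i = \{ p_0 < p \le z : p \mid l_i \}.$$
Fix a real point as well. We then obtain data at $S$, and these take finitely many values for fixed $p_0$, by Lemma~\ref{lemma:constant}. For $p \in Q$, let
$\pi_p$ be $p$ times an independent, uniformly distributed element of $\EE$. This gives data at $Q$.

\begin{lemma} \label{lemma:symbols}
Keep the data at $S$ and the sequence of types of the primes of $Q$, and replace the data at $Q$ by uniformly distributed data. This changes the joint
distribution by $O(1/j_0)$ in total variation, uniformly in $J$.
\end{lemma}

\begin{proof}
Let $I_j = (\exp(j),\exp(j+1)]$ for $j_0 \le j < J$. Outside an event of probability $O(\sum_j j^{-2})$, each $I_j$ contains at most one prime of $Q$. Reveal
the intervals in increasing order. Given the past, and given that $I_j$ contains exactly one prime $p$ of $Q$, of a given type, the probability of each $p$ is
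proportional to $p^{-1}(1 + O(1/p))$. Given $p$, the symbols $\gamma_p$ and $\eta_p$ are uniform and independent.

Let $G_j$ be the set of squarefree integers, of either sign, composed of primes of $S$ and earlier primes of $Q$. If the character $\psi_p$ of $G_j$ were uniformly
distributed, then $\lambda_p$ and the $c_{pp'}$ with $p' < p$ would be uniform and independent, because $\KK/\EE$ is dual to $\EE$. Let $b_j(k) \le 1$ be the absolute value
of the mean of the Legendre symbol $(k/p)$. By Fourier inversion, $\psi_p$ is within $\sum_{1 \ne k \in G_j} b_j(k)$ of being uniform. The probability that
$k \in G_j$ is $O(n^{\nu(k)}/|k|)$, where $\nu(k)$ is the number of prime factors. So it is enough to prove that
$$\sum_k \frac{n^{\nu(k)}}{|k|} \, b_j(k) \ll j^{-2},$$
where $k \ne 1$ runs over the squarefree integers with no prime factor above $\exp(j)$.

Let $C$ be a large constant. For $|k| \le j^C$, the Siegel--Walfisz theorem gives $b_j(k) \ll \exp(-c \sqrt{j})$. The terms with $|k| > \exp(j^2)$ contribute at most
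$$\exp(-j) \sum_k n^{\nu(k)} |k|^{-1+1/j} \ll \exp(-j) \, j^{3n}.$$
For the other terms we use~\cite[Lemma~2]{FI}: for coefficients bounded by one and supported on odd integers,
$$\sum_{k \le D} \sum_{k' \le D'} \alpha_k \alpha'_{k'} \left( \frac{k}{k'} \right) \ll D D' \min(D,D')^{-1/6} (\log 3DD')^{7/6}.$$
This gives $\sum_{D < |k| \le 2D} b_j(k) \ll D j^4 \min(D,\exp(j))^{-1/6}$ for $D \le \exp(j^2)$. By the Cauchy--Schwarz inequality, each of the $O(j^2)$ remaining
dyadic ranges contributes $O(j^{C' - C/12})$, where $C'$ depends only on $n$. Taking $C$ large proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:main}]
Fix a closed rectangle $\BB \subset (0,1)^2$ on which $0 < l_i < 1$ for all $i$. The data at $\infty$ are constant on the cone over $\BB$. We count integer pairs
in $H\BB$ as $H \rightarrow \infty$. Put $\kappa = 1/100n$, and let $J = \lceil \kappa \log H \rceil$.

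Lachand~\cite{Lachand} proved that, for pairwise affinely independent linear forms with values in $[0,H]$ on a convex subset of $[-H,H]^2$, the number of lattice points at which $k$ given
forms have no prime factor above $H^{1/u}$ is $\varrho(u)^k$ times the area, up to $o(H^2)$. Here $u$ is fixed and $\varrho$ is Dickman's function, which equals $1 - \log u$ for
$1 \le u \le 2$. By inclusion--exclusion, the pairs for which every $l_i$ has a prime factor $u_i > H^{1-\kappa}$ make up a limiting proportion
$$(-\log(1-\kappa))^n > (100n)^{-n}.$$
Discard the pairs whose image in $\Omega$ is not in $\Omega^0$, and those with a common prime factor above $z$. These make up a proportion $O(1/p_0) + o(1)$. Call the
remaining pairs \emph{admissible}. For an admissible pair, every prime factor of $l_i/u_i$ is at most $z$. So it is of the kind considered in \S\ref{section:system}, for the
sets $S$ and $Q_i$ attached to its image in $\Omega^0$.

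Call a point of $\Omega^0$ \emph{exceptional} if no choice of the $\pi_p$ makes its data good. For fixed $p_0$ and $H \rightarrow \infty$, Chebyshev's inequality shows that
$|Q_i|/\log J \rightarrow 1$ in probability for each $i$. By Theorem~\ref{theorem:moment}, Lemma~\ref{lemma:symbols} and~\eqref{eq:chi}, the exceptional set has measure at most
$$\sum_T 2^{2+\chi(T)} + O(1/j_0) + o(1) \le 2^{3-\delta} + O(1/j_0) + o(1).$$

We transfer this bound to integer pairs with a sieve. There is a modulus $q_0$, composed of primes up to $p_0$ and independent of $H$, such that the data of an admissible pair depend only on
its class modulo
$$q = q_0 \prod_{p \in Q} p^2 \le q_0 H^{1/50}.$$
Fix $Q$ and such a class. We sieve the pairs in this class by the primes $p_0 < p \le z$ outside $Q$, requiring that $p \nmid l_1 \cdots l_n$. Each prime removes a proportion at most
$n/p$. We use the fundamental lemma~\cite[Corollary~6.10]{Opera} in dimension $n$, at level $z^{9n+1} \ll H^{1/10}$. It bounds the sifted count by $1 + K_0^{10}\exp(-1)$
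times the expected count, plus the remainder terms, where $K_0$ is the constant in the dimension condition. Here $K_0 \rightarrow 1$ as $p_0 \rightarrow \infty$. The remainder terms total
$O(H^{13/10})$, while the expected count is $\gg H^{19/10}$. So for large $p_0$ and $H$, the proportion of pairs which are admissible, with this $Q$ and this class, is at most twice
the measure of the corresponding subset of $\Omega^0$. These subsets are disjoint.

It follows that the admissible pairs which are not exceptional make up a proportion at least
$$(100n)^{-n} - 2^{4 - g(g-1)/2} - O(1/j_0) - o(1).$$
For $g \ge 60$ we have $n \log_2(100n) + 4 < g(g-1)/2$. So this is bounded below by a positive constant once $j_0$ is fixed and large. By Lemma~\ref{lemma:good}, each such pair gives
a value $t = a/b$ of height at most $H$ for which $A_{e,t}$ satisfies (BK). Finally, the pairs with greatest common divisor above $G$ make up a proportion $O(1/G)$, and each $t$ arises from
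at most $G$ of the others. Taking $G$ large, we obtain $\gg H^2$ distinct values of $t$.
\end{proof}

\end{document}
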